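\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vV}{{\bf V}}
\newcommand{\vn}{{\bf n}}
\newcommand{\vX}{{\bf X}}
\newcommand{\vph}{\boldsymbol{\varphi}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tS}{\mathbb{S}}
\newcommand{\tI}{\mathbb{I}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Weak solutions for two immiscible compressible fluids with different viscosities in time dependent domains}
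\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two barotropic Newtonian fluids, separated by a sharp interface without surface tension, fill a moving three-dimensional container with slip walls. We construct global-in-time weak solutions for finite energy data of any size and for any ratio of the viscosities. The proof combines a penalization scheme with an inequality that replaces the effective viscous flux identity when the viscosity jumps across an unknown interface.
\end{abstract}

\section{Introduction}\label{i}

In flows of two fluids that do not mix, such as gas bubbles in a liquid or two layers in a shaken tank, the interface may fold, break up and reconnect. A description valid for large data and long times must therefore be a weak one. We extend the density $\vr_i$ of the $i$-th fluid by zero outside the region it occupies and set $\vr=\vr_1+\vr_2$. In the absence of surface tension, the motion obeys the \emph{two-phase Navier--Stokes system}
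\begin{gather}
\partial_t\vr_i+\Div(\vr_i\vu)=0,\quad i=1,2,\qquad \vr_1\vr_2=0, \label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p=\Div\tS . \label{i2}
\end{gather}
Equation (\ref{i2}) holds across the interface, where it expresses the continuity of the normal stress. Each fluid has its own \emph{Newton law}: on the set $\{\vr_i>0\}$,
\begin{equation}\label{i3}
\tS=\tS_i(\nabla\vu):=\mu_i\Big(\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\tI\Big)+\eta_i\Div\vu\,\tI,
\qquad \mu_i>0,\ \eta_i\ge0 .
\end{equation}
Each also has its own equation of state:
\begin{equation}\label{i4}
p=\pi_1(\vr_1)-y(\vr_1)+\pi_2(\vr_2),\qquad \pi_i(z)=a_iz^{\gamma_i},\qquad
y(z)=\begin{cases} bz^{-\alpha},& z>0,\\ 0,& z=0,\end{cases}
\end{equation}
with $a_i>0$, $\alpha>0$, $b\ge0$. For $b>0$ the first fluid is a \emph{liquid}, which resists rarefaction by a tension $y$, like the cold pressure in \cite{BD}. For $b=0$ both fluids are isentropic \emph{gases}.

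The container is $\Omega_t=\vX(t,\Omega_0)$, where $\vX$ is the flow of a given vector field $\vV$. We write $\Gamma_t=\partial\Omega_t$ and $Q_T=\{(t,x)\,|\,0<t<T,\ x\in\Omega_t\}$. We prescribe \emph{complete slip} on the wall and the initial state:
\begin{gather}
(\vu-\vV)\cdot\vn=0,\qquad [\tS\vn]_{\rm tan}=0\quad\mbox{on }\Gamma_t, \label{i5}\\
\vr_i(0,\cdot)=\vr_{i,0},\qquad (\vr\vu)(0,\cdot)={\bf m}_0 . \label{i6}
\end{gather}

We prove that (\ref{i1}--\ref{i6}) has global weak solutions, with no restriction on the size of the data or on the viscosities. For one fluid this is the theory of Lions \cite{L} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. For two fluids with a regular interface, solutions are known for short times or in perturbative regimes, see Tani \cite{Ta}, Jang, Tice and Wang \cite{JTW}, and Zodji \cite{Z1,Z2}. One space dimension is treated by Bresch, Burtea and Lagouti\`ere \cite{BBL}.

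Large weak solutions with two densities in three dimensions were obtained by Vasseur, Wen and Yu \cite{VWY}, Novotn\'y and Pokorn\'y \cite{NP}, and Wen \cite{W}. In these works both fluids have \emph{the same} viscosities. Closest to our problem is the paper of Feireisl and Novotn\'y \cite{FN2}, who allow different rheologies and construct dissipative varifold solutions. Their constitutive law forces $\Div\vu$ to be bounded, which excludes Newtonian fluids. To our knowledge, the problem with $\mu_1\ne\mu_2$ has been open even for a container at rest.

The obstacle is compactness of the density. It is usually deduced from the effective viscous flux identity, which requires the shear viscosity to be constant or regular, see \cite{L,F}. Here the viscosity jumps across an interface, and compactness of that interface is itself part of what must be proved.

Our treatment of the wall rests on an idea of Feireisl, Kreml, Ne\v casov\'a, Neustupa and Stebel \cite{FKNNS}, devised for one fluid in a domain with prescribed motion. The fluid is continued by vacuum to a fixed domain, the geometry is stored in a variable viscosity coefficient, and one shows only in the limit that no mass crosses the boundary. Our scheme applies this to the wall and has similar features at the unknown interface:
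\begin{enumerate}
\item Both fluids are placed in a torus. As in \cite{FKNNS}, impermeability of the wall is penalized by a factor $1/\ep$, and the viscosity outside the container is multiplied by a small $\delta$.
\item The interface enters only through a smooth viscosity coefficient computed from $\vr_1$. The two densities are allowed to overlap.
\item As $\ep\to0$, the mass outside the container disappears and the fluids separate.
\item As $\delta\to0$, the exterior stress disappears and the viscosity becomes discontinuous.
\end{enumerate}
The new ingredient, used in both limits, is Lemma \ref{Lfund}. It bounds the correlation of the pressure and $\Div\vu$ from below, with an error \emph{linear} in the volume fraction not occupied by a given fluid. This is enough to keep each fluid pure.

Section \ref{m} contains the weak formulation and the main theorem. The penalized problem is solved in Section \ref{p}. Compactness is proved in Section \ref{c} and applied to the two limits in Section \ref{s}. Section \ref{d} comments on the hypotheses.

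\section{Preliminaries, weak formulation, main result}\label{m}

For a function $B=B(\vr_1,\vr_2)$ we put $B_i^*=\vr_i\partial_{\vr_i}B$, understood as $0$ where $\vr_i=0$, and $B^*=B_1^*+B_2^*$. Let $\cB$ be the class of $B\in C^1([0,\infty)^2)$ such that $B$, $B_1^*$, $B_2^*$ are bounded. The potential energy is
\[
P=\frac{\pi_1(\vr_1)}{\gamma_1-1}+\frac{\pi_2(\vr_2)}{\gamma_2-1}+\frac{y(\vr_1)}{1+\alpha}.
\]

A \emph{weak solution} is a quadruple $(\vr_1,\vr_2,\vu,\tS)$ with the following properties. The densities are non-negative, vanish outside $Q_T$, and satisfy $\vr_1\vr_2=0$ a.e. The stress is symmetric and satisfies (\ref{i3}) a.e. on $\{\vr_i>0\}$, $i=1,2$. Moreover,
\begin{equation}\label{m1}
\begin{gathered}
P,\ \vr|\vu|^2\in L^\infty(0,T;L^1(\R^3)),\qquad \vu\in L^2(0,T;W^{1,2}(\R^3)),\\
\tS\in L^2(Q_T),\qquad (\vu-\vV)\cdot\vn|_{\Gamma_t}=0\ \mbox{ for a.a. } t.
\end{gathered}
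\end{equation}
For $B=\vr_1$, $B=\vr_2$, and all $B\in\cB$,
\begin{equation}\label{m2}
\partial_tB+\Div(B\vu)=(B-B^*)\Div\vu,\qquad B|_{t=0}=B(\vr_{1,0},\vr_{2,0})
\end{equation}
in the sense of distributions in $[0,T)\times\R^3$. The momentum equation holds in the form
\begin{equation}\label{m3}
\iint_{Q_T}\big(\vr\vu\cdot\partial_t\vph+\vr\vu\otimes\vu:\nabla\vph+p\Div\vph-\tS:\nabla\vph\big)
=-\int_{\Omega_0}{\bf m}_0\cdot\vph(0,\cdot)
\end{equation}
for all $\vph\in C_c^\infty([0,T)\times\R^3;\R^3)$ with $\vph\cdot\vn|_{\Gamma_t}=0$. Finally, for a.a. $\tau$,
\begin{multline}\label{m4}
\Big[\int_{\Omega_t}\Big(\frac12\vr|\vu|^2+P-\vr\vu\cdot\vV\Big)\Big]_{t=0}^{t=\tau}+\iint_{Q_\tau}\tS:\nabla\vu\\
\le\iint_{Q_\tau}\big(\tS:\nabla\vV-\vr\vu\cdot\partial_t\vV-\vr\vu\otimes\vu:\nabla\vV-p\Div\vV\big).
\end{multline}

Taking $B=\vr_i/(\vr_i+\lambda)$ in (\ref{m2}) and letting $\lambda\to0$, we see that $\chi=1_{\{\vr_i>0\}}$ solves $\partial_t\chi+\vu\cdot\nabla\chi=0$. Thus the interface moves with the fluid.

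\begin{Theorem}\label{T}
Let $\Omega_0\subset\R^3$ be a smooth bounded domain, $T>0$, and $\vV\in C_c^\infty([0,T]\times\R^3;\R^3)$. Let $\mu_i>0$ and $\eta_i\ge0$ be arbitrary, and let
\begin{equation}\label{m5}
\gamma_1\ge\gamma_2>\frac32,\qquad \frac2{\gamma_1}+\frac1{\gamma_2}\le\frac53 .
\end{equation}
Suppose that $\vr_{i,0}\ge0$ vanish outside $\Omega_0$, $\vr_{1,0}\vr_{2,0}=0$, $\vr_0=\vr_{1,0}+\vr_{2,0}\not\equiv0$, ${\bf m}_0=0$ on $\{\vr_0=0\}$, and
\[
\int_{\{\vr_0>0\}}\Big(\frac{|{\bf m}_0|^2}{\vr_0}+P(\vr_{1,0},\vr_{2,0})\Big)<\infty .
\]
Then (\ref{i1}--\ref{i6}) has a weak solution on $(0,T)$ with the following additional property.

{\rm (i)} If $b>0$, then, with $\chi=1_{\{\vr_1>0\}}$,
\[
\tS=\chi\,\tS_1(\nabla\vu)+(1-\chi)\,\tS_2(\nabla\vu)\quad\mbox{a.e. in }Q_T .
\]

{\rm (ii)} If $b=0$, then on the vacuum set $Q_T\cap\{\vr=0\}$, where (\ref{i3}) prescribes nothing,
\begin{equation}\label{m6}
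\tS:\nabla\vu\ge c_0\Big(|\tS|^2+\Big|\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\tI\Big|^2\Big),
\end{equation}
where $c_0>0$ depends only on the viscosities.
\end{Theorem}

For $\gamma_1\ge\gamma_2$, condition (\ref{m5}) holds whenever $\gamma_2\ge9/5$, the range obtained in \cite{W} for equal viscosities. It also holds for every $\gamma_2>3/2$ if $\gamma_1\ge2$. From now on
\begin{equation}\label{m7}
\gamma=\gamma_2,\qquad \vartheta=\min\Big\{\frac23-\frac1\gamma,\ \frac14\Big\},\qquad\mbox{so that }\ \gamma_1(1+\vartheta)\ge2 .
\end{equation}

Let $\T$ be the torus obtained from a cube containing $\overline\Omega_0$ and the spatial support of $\vV$ in its interior, and let $Q=(0,T)\times\T$. We abbreviate $L^r(0,T;X(\T))$ by $L^rX$. The operator $K_\ep$ is the spatial convolution with a standard even mollifier of radius $\ep$. The operator $\Delta^{-1}$ annihilates constants, and $R_{jk}=\partial_j\partial_k\Delta^{-1}$. Besides Young measures and the Aubin--Lions--Simon lemma \cite{Si}, we use four known results.

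\medskip\noindent
{\bf (A) Commutators} \cite{Ca,CM,DL}. If $2<q<\infty$ and $1/s=1/2+1/q$, then, uniformly in $\ep$,
\[
\|[a,R_{jk}]f\|_{W^{1,s}(\T)}+\|[a,K_\ep]f\|_{W^{1,s}(\T)}\le C\|a\|_{W^{1,2}(\T)}\|f\|_{L^q(\T)} .
\]
The first bound is Calder\'on's. It transfers to $\T$ because the periodic and Euclidean kernels differ locally by a smooth function.

\medskip\noindent
{\bf (B) Chain rule} \cite{DL}. For $\vw\in L^2W^{1,2}$ put $D_\vw f=\partial_tf+\Div(f\vw)-f\Div\vw$. If $f\in L^\infty(Q;\R^m)$, $D_\vw f\in L^1(Q)$ and $\Phi\in C^1$, then $D_\vw\Phi(f)=\nabla\Phi(f)\cdot D_\vw f$, with initial value $\Phi(f|_{t=0})$. The same regularization gives the product rule for functions $f$ that lie in $L^\infty L^q$ for all $q<\infty$ and have $D_\vw f\in L^2L^s$ for some $s>1$.

\medskip\noindent
{\bf (C) Korn's inequality} \cite[Theorem 10.17]{FN1}. If $r\ge0$, $\int_{\Omega_t}r\ge M_1>0$ and $\int_{\Omega_t}r^\gamma\le M_2$, then
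\[
\|{\bf v}\|_{W^{1,2}(\Omega_t)}\le C(M_1,M_2)\Big(\Big\|\nabla{\bf v}+\nabla^t{\bf v}-\frac23\Div{\bf v}\,\tI\Big\|_{L^2(\Omega_t)}+\int_{\Omega_t}r|{\bf v}|\Big).
\]
The constant is uniform in $t\in[0,T]$, since the inequality is stable under $C^1$-small deformations of the domain.

\medskip\noindent
{\bf (D) Bogovskii's operator} \cite[Theorem 10.11]{FN1}. The divergence has a linear right inverse $\mathfrak B$ which, for all $1<q<\infty$, is bounded from the functions of zero mean in $L^q(\Omega_0)$ to $W_0^{1,q}(\Omega_0)$. It is also bounded from the elements of $[W^{1,q'}(\Omega_0)]^*$ vanishing on constants to $L^q(\Omega_0)$.

\section{Penalization}\label{p}

\subsection{The penalized problem}

Let $0<\ep,\delta<1$. We replace the tension and its potential by the bounded functions
\[
y_\delta(z)=\frac{bz}{(z+\delta)^{1+\alpha}},\qquad Y_\delta(z)=z\int_z^\infty\frac{y_\delta(\xi)}{\xi^2}\,{\rm d}\xi,\quad Y_\delta(0)=0 .
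\]
Then $|y_\delta^*|\le Cy_\delta$ and $Y_\delta^*-Y_\delta=-y_\delta$. As $\delta\downarrow0$, we have $y_\delta\uparrow y_0:=y$ and $Y_\delta\uparrow y/(1+\alpha)$. Integrating only over $(z,2z+\delta)$, we also find
\begin{equation}\label{p1}
Y_\delta(z)\ge2^{-1-\alpha}\,y_\delta(z)\log(2+\delta/z).
\end{equation}
With $\pi_i=\pi_i(\vr_i)$, we set
\begin{gather*}
p_\delta=\pi_1+\pi_2-y_\delta(\vr_1),\qquad P_\delta=\sum_i\frac{\pi_i}{\gamma_i-1}+Y_\delta(\vr_1),\qquad \Lambda=\delta\sum_i\vr_i\pi_i,\\
\chi_\delta=K_\delta\Big[\frac{\vr_1}{\vr_1+\delta}\Big],\qquad A=\chi_\delta\tS_1+(1-\chi_\delta)\tS_2,\qquad \vw=K_\ep\vu .
\end{gather*}
At each point, $A$ is a symmetric non-negative operator on matrices. With $\mu=\min\mu_i$, integration by parts gives
\begin{equation}\label{p2}
\int_\T A\nabla{\bf v}:\nabla{\bf v}\ge\frac\mu2\int_\T\Big|\nabla{\bf v}+\nabla^t{\bf v}-\frac23\Div{\bf v}\,\tI\Big|^2\ge\mu\int_\T|\nabla{\bf v}|^2 .
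\end{equation}
Let $\omega=1$ in $Q_T$ and $\omega=\delta$ in $Q\setminus Q_T$. The \emph{penalized problem} consists of the equations
\begin{equation}\label{p3}
\partial_t\vr_i+\Div(\vr_i\vw)=-\delta\vr_i\pi_i\ \mbox{ in }Q,\qquad \vr_i(0,\cdot)=K_\ep\min\{\vr_{i,0},1/\delta\}+\ep,
\end{equation}
and of the identity
\begin{multline}\label{p4}
\Big[\int_\T\vr\vu\cdot\vph\Big]_0^\tau=\int_0^\tau\!\!\int_\T\Big(\vr\vu\cdot(\partial_t\vph+\vw\cdot\nabla\vph)+K_\ep p_\delta\Div\vph-\omega A\nabla\vu:\nabla\vph-\Lambda\vu\cdot\vph\Big)\\
-\frac1\ep\int_0^\tau\!\!\int_{\Gamma_t}(\vu-\vV)\cdot\vn\ \vph\cdot\vn
\end{multline}
for all smooth periodic $\vph$. The initial velocity equals ${\bf m}_0/\vr_0$ where this quotient is defined and has modulus at most $1/\delta$, and is zero elsewhere. Mollified transport with damping was used in a similar way by Bresch and Burtea \cite{BB}.

To solve the problem, take $\vu$ and $\vph$ in the space of trigonometric polynomials of degree at most $N$. For given $\vu$, (\ref{p3}) has a unique positive classical solution, found by characteristics. The mass matrix is positive definite and all terms depend on $\vu$ in a locally Lipschitz way. The contraction principle therefore gives a local solution. Testing with $\vu$, we obtain for $E=\int_\T(\frac12\vr|\vu|^2+P_\delta)$ that
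\begin{equation}\label{p5}
E'+\int_\T\Big(\omega A\nabla\vu:\nabla\vu+\frac12\Lambda|\vu|^2+\delta\sum_i(P_\delta)_i^*\pi_i\Big)+\frac1\ep\int_{\Gamma_t}(\vu-\vV)\cdot\vn\ \vu\cdot\vn=0 .
\end{equation}
Here
\[
\sum_i(P_\delta)_i^*\pi_i\ge\sum_i\pi_i^2-y_\delta\pi_1,\qquad y_\delta\pi_1\le C(y_\delta+\pi_1)\le CP_\delta,
\]
and the boundary term is at least $-C/\ep$. Hence $E$ and, by (\ref{p2}), $\|\nabla\vu\|_{L^2(Q)}$ are bounded independently of $N$. It follows that $\nabla\vw$ is bounded in $L^2C^k$ for every $k$, so the $\vr_i$ are bounded above and away from zero. Then $\vu$ is bounded in $L^\infty L^2$ and the $\vr_i$ are bounded in $C^1(\overline Q)$. In particular, the solution extends to $[0,T]$.

As $N\to\infty$, a subsequence of the densities converges uniformly and the velocities converge weakly in $L^2W^{1,2}$. The momenta converge in $C_{\rm weak}([0,T];L^2)$, hence strongly in $L^2W^{-1,2}$. This gives a solution of (\ref{p3}), (\ref{p4}), which satisfies the integrated form of (\ref{p5}) as an inequality. Its densities are Lipschitz, so for $B\in\cB$ and $B=\vr_i$,
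\begin{equation}\label{p6}
\partial_tB+\Div(B\vw)=(B-B^*)\Div\vw-\delta\sum_iB_i^*\pi_i .
\end{equation}

\subsection{Energy inequality and uniform bounds}

We subtract (\ref{p4}) with $\vph=\vV$ from the energy inequality and use
\[
\Lambda\vu\cdot\vV\le\frac14\Lambda|\vu|^2+\frac\delta2\sum_i\pi_i^2+C\delta .
\]
This gives, for a.a. $\tau$,
\begin{multline}\label{p7}
\Big[E-\int_\T\vr\vu\cdot\vV\Big]_0^\tau+\int_0^\tau\!\!\int_\T\Big(\omega A\nabla\vu:\nabla\vu+\frac14\Lambda|\vu|^2+\frac\delta2\sum_i\pi_i^2\Big)+\frac1\ep\int_0^\tau\!\!\int_{\Gamma_t}|(\vu-\vV)\cdot\vn|^2\\
\le\int_0^\tau\!\!\int_\T\Big(\omega A\nabla\vu:\nabla\vV-\vr\vu\cdot(\partial_t\vV+\vw\cdot\nabla\vV)-K_\ep p_\delta\Div\vV+C\delta(1+P_\delta)\Big).
\end{multline}
The mass does not increase and $|p_\delta|\le CP_\delta$, so only the difference $\vw-\vu$ needs attention. With $q=2\gamma/(\gamma-1)<6$ and $\kappa=3/q-1/2>0$,
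\[
\int_\T\vr|\vu||\vw-\vu|\le\|\sqrt\vr\vu\|_{L^2}\|\vr\|_{L^\gamma}^{1/2}\|\vw-\vu\|_{L^q}\le C\ep^\kappa(1+E)\|\nabla\vu\|_{L^2}.
\]
By (\ref{p2}) and Young's inequality,
\[
E(\tau)\le C+C\int_0^\tau\big(1+E+\ep^{2\kappa}\delta^{-1}(1+E)^2\big).
\]
For $\ep\le\ep(\delta)$, comparison with the corresponding ordinary differential equation yields
\begin{equation}\label{p8}
\operatorname*{ess\,sup}_{(0,T)}E+\iint_Q\Big(\omega A\nabla\vu:\nabla\vu+\Lambda|\vu|^2+\delta\sum_i\pi_i^2\Big)+\frac1\ep\int_0^T\!\!\int_{\Gamma_t}|(\vu-\vV)\cdot\vn|^2\le C,
\end{equation}
with $C$ \emph{independent} of $\ep$ and $\delta$.

Since $\vr_i\pi_i\le C(1+\pi_i^{5/3})$, we deduce
\begin{equation}\label{p9}
\|\Lambda\|_{L^1(Q)}\le C\delta^{1/6},\qquad \|\Lambda\vu\|_{L^1(Q)}\le C\delta^{1/12}.
\end{equation}
For small $\delta$ the total mass therefore stays above $\frac12\int\vr_0$. Together with (\ref{p2}), (\ref{p8}) and Poincar\'e's inequality, this gives
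\begin{equation}\label{p10}
\|\vu\|_{L^2W^{1,2}}\le C(\delta).
\end{equation}

\section{Compactness}\label{c}

We treat both limits at once. Let $(\vr_{1,n},\vr_{2,n},\vu_n)$, with $\vr_{i,n}\ge0$, be a sequence defined on $Q$, in one of two situations:
\begin{itemize}
\item[(I)] $\delta_n=\delta>0$ and $K_n=K_{\ep_n}$, where $\ep_n\to0$. The initial densities are those of (\ref{p3}).
\item[(II)] $\delta_n\to\delta=0$, $K_n$ is the identity, and $\vr_{1,n}\vr_{2,n}=0$. The initial densities are $\min\{\vr_{i,0},1/\delta_n\}$.
\end{itemize}
Let $y_n,p_n,P_n,\chi_n,A_n$ be the quantities of Section \ref{p} computed from $\vr_{i,n}$ and $\delta_n$. Put $\vw_n=K_n\vu_n$, $\tS_n=A_n\nabla\vu_n$ and $D_n=D_{\vw_n}$. We assume:
\begin{itemize}
\item[(H1)] $\vr_n|\vu_n|^2$ and $P_n$ are bounded in $L^\infty L^1$, and $\vu_n$ in $L^2W^{1,2}$. Further, $\sqrt{\delta_n}\,\pi_i(\vr_{i,n})$ is bounded in $L^2(Q)$, while $\pi_i(\vr_{i,n})$ and $y_n$ are bounded in $L^{1+\vartheta}(Q)$.
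\item[(H2)] Equation (\ref{p6}) holds in $[0,T)\times\T$ with $\vw_n$ and $\delta_n$, for $B\in\cB$ and $B=\vr_i$.
\item[(H3)] $\partial_t(\vr_n\vu_n)+\Div(\vr_n\vu_n\otimes\vw_n)=\Div(\tS_n-K_np_n\tI)+{\bf F}_n$ in $\mathcal D'(Q_T)$, where ${\bf F}_n$ converges weakly in $L^1$.
\item[(H4)] The weak limits $r_i$ of $\vr_{i,n}$ vanish outside $Q_T$.
\end{itemize}
We pass to subsequences freely. Let $\vu$ and $\tS$ be the weak limits of $\vu_n$ and $\tS_n$, and let $r=r_1+r_2$.

\begin{Proposition}\label{P}
Under these hypotheses, $\vr_{i,n}\to r_i$ a.e. in $Q$, $r_1r_2=0$, and $y_n\to y_\delta(r_1)$, $p_n\to p_\delta(r_1,r_2)$ in $L^1(Q)$. Moreover, $\vr_n\vu_n\rightharpoonup r\vu$ and $\vr_n\vu_n\otimes\vw_n\rightharpoonup r\vu\otimes\vu$ in $L^1(Q)$. Inequality (\ref{m6}) holds a.e. in $Q_T$, and for continuous $\zeta\ge0$ on $\overline Q$,
\begin{equation}\label{c1}
\iint_{Q_T}\zeta\,\tS:\nabla\vu\le\limsup_{n\to\infty}\iint_{Q_T}\zeta\,\tS_n:\nabla\vu_n .
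\end{equation}
\end{Proposition}

The proof occupies the remainder of this section.

\subsection{Weak limits}

The convective terms are standard. By the Aubin--Lions--Simon lemma, $\vr_{i,n}\to r_i$ in $L^2W^{-1,2}$, so $\vr_n\vu_n\rightharpoonup r\vu$. The momenta are bounded in $L^\infty L^{2\gamma/(\gamma+1)}$, where the exponent exceeds $6/5$. By (H3), for $s<2$ close to $2$,
\begin{equation}\label{c2}
\vr_n\vu_n\to r\vu\quad\mbox{in }L^2(I;W^{-1,s'}(O))\quad\mbox{for all cylinders }I\times O\Subset Q_T .
\end{equation}
The sequence $\vr_n\vu_n\otimes\vw_n$ is bounded in $L^2L^{6\gamma/(4\gamma+3)}$. Its limit is identified by (\ref{c2}) in $Q_T$. Outside $Q_T$ the limit is zero, because $\vr_n\to0$ in measure there.

Let $\nu=\nu_{t,x}$ be the Young measure of $(\vr_{1,n},\vr_{2,n},y_n,y_n^*,d_n)$, where
\[
y_n^*=y_{\delta_n}^*(\vr_{1,n}),\qquad d_n=\Div\vw_n-\Div\vu .
\]
In this section $\vr_1,\vr_2,d$ denote the first, second and last variables of $\nu$. We write $\av{\cdot}$ for the mean and $\var$ for the variance with respect to $\nu$. Thus $r_i=\av{\vr_i}$, $\av d=0$, and $\Theta:=\av{d^2}^{1/2}\in L^2(Q)$. By (\ref{m7}), $r_1\in L^2(Q)$.

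We claim that \emph{the third and fourth variables equal $y_\delta(\vr_1)$ and $y_\delta^*(\vr_1)$ $\nu$-almost surely}. Only case (II) with $b>0$ needs proof. On $\{\vr_1>0\}$ the claim follows from locally uniform convergence. It remains to exclude tension at zero density.

Consider the set $\{y_n>\lambda,\ \vr_{1,n}<a\}$. Where $\vr_{1,n}\ge\delta_n^{1+\alpha/2}$ on this set, we have $y_n\ge c\min\{a^{-\alpha},\delta_n^{-\alpha/2}\}$. On the rest of it, (\ref{p1}) gives $P_n\ge c\lambda\log(1/\delta_n)$. By the bound on $P_n$, the measure of the set tends to zero when first $n\to\infty$ and then $a\to0$. Since $|y_n^*|\le Cy_n$, the claim follows.

We may thus write $p=p_\delta(\vr_1,\vr_2)$ under $\av{\cdot}$. In case (I) the tension is bounded, and in case (II) $\min\{\pi_1+\pi_2,y_n\}$ is bounded. In either case
\begin{equation}\label{c3}
\pi_1+\pi_2+y_\delta\le|p|+C,
\end{equation}
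both along the sequence and $\nu$-almost surely.

Let $\overline\chi$ and $v$ be the weak limits of $\chi_n$ and $(\chi_n-\overline\chi)^2$. In case (I), $\chi_n$ is precompact in $C(\overline Q)$ by (H2), so $v=0$. In case (II), for $\delta_n\le\lambda$,
\[
\frac{\vr_{1,n}}{\vr_{1,n}+\lambda}\le\frac{\vr_{1,n}}{\vr_{1,n}+\delta_n}\le\frac\lambda{\vr_{2,n}+\lambda}.
\]
Letting $n\to\infty$ and $\lambda\to0$, we get
\begin{equation}\label{c4}
\nu\{\vr_1>0\}\le\overline\chi\le\nu\{\vr_2=0\}\qquad\mbox{in case (II)}.
\end{equation}
Since $v\le\overline\chi(1-\overline\chi)$, in both cases
\begin{equation}\label{c5}
v\le\nu\{\vr_i=0\},\qquad i=1,2 .
\end{equation}

\subsection{Transported sequences}

Fix a free ultrafilter on $\mathbb N$. Limits in $n$ are taken along it. Every bounded sequence $f_n$ in a reflexive space then has a weak limit $\overline f$, and limits already identified are unchanged. Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth, odd, concave on $[0,\infty)$, equal to $z$ on $[0,1]$, and constant on $[3,\infty)$.

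Let $\cA$ be the set of sequences $f=(f_n)$ such that
\begin{align*}
&f_n\ \mbox{ is bounded in }L^\infty L^q\mbox{ for all }q<\infty,\\
&D_nf_n\ \mbox{ is bounded in }L^2L^s\mbox{ for all }s<2 .
\end{align*}

\begin{Lemma}\label{Lalg}
The set $\cA$ is an algebra, invariant under $R_{jk}$ and $(K_n)$. It contains the constant sequences from $C^\infty(\overline Q)$ and the sequences $B(\vr_{1,n},\vr_{2,n})$ for $B\in\cB$, $T_k(p_n)$, $T_k(y_n)$ and $\chi_n$. If $f\in\cA$ and $g_n$ is bounded in $L^2W^{1,2}$, then $f_n\to\overline f$ in $C([0,T];W^{-1,2})$ and $f_ng_n\rightharpoonup\overline f\,\overline g$.
\end{Lemma}

\begin{proof}
Products are covered by (B). If $L$ is $R_{jk}$ or a mollifier, then
\[
D_n(Lf_n)=L(D_nf_n+f_n\Div\vw_n)+\Div([\vw_n,L]f_n)-(Lf_n)\Div\vw_n,
\]
and (A) gives the invariance.

By (H2), $D_nB=-\sum_iB_i^*(\Div\vw_n+\delta_n\pi_i)$. This is bounded in $L^2(Q)$ whenever the $B_i^*$ are bounded along the sequence. In view of (\ref{c3}), this applies to $T_k(p_n)$, $T_k(y_n)$ and $\vr_{1,n}/(\vr_{1,n}+\delta_n)$. Mollifying the last sequence gives $\chi_n$.

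Finally, $\partial_tf_n$ is bounded in $L^2W^{-1,s}$, so the last assertion follows from the Arzel\`a--Ascoli theorem.
\end{proof}

For matrix fields put $\cR f=\nabla\Delta^{-1}\Div f$. This is the orthogonal projection in $L^2(\T)$ onto gradients. The next lemma extends Lions' argument \cite{L} from functions of the density to all of $\cA$.

\begin{Lemma}\label{Lflux}
For $f\in\cA^{3\times3}$ and $\psi\in C_c^\infty(Q_T)$,
\begin{equation}\label{c6}
\lim_n\iint_Q\psi\,(\tS_n-K_np_n\tI):\cR f_n=\iint_Q\psi\,(\tS-\av p\tI):\cR\overline f .
\end{equation}
\end{Lemma}

\begin{proof}
Let ${\bf z}_n=\Delta^{-1}\Div f_n$ and $\vph_n=\psi{\bf z}_n$. With summation over $k,l$,
\[
(D_n{\bf z}_n)_j=\Delta^{-1}\partial_l\big(D_nf_{n,jl}+f_{n,jl}\Div\vw_n\big)+[w_{n,k},R_{kl}]f_{n,jl}.
\]
By (A), $D_n\vph_n$ is bounded in $L^2W^{1,s}$ for all $s<2$. Also, $\vph_n$ is bounded in $L^\infty W^{1,q}$ for all $q<\infty$, so $\partial_t\vph_n$ is bounded in $L^2L^q$ for all $q<6$. The same bounds hold for ${\bf z}_n$, which therefore converges uniformly.

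These bounds make $\vph_n$ an admissible test function in (H3), by mollification:
\[
\iint_Q\big(\vr_n\vu_n\cdot D_n\vph_n+{\bf F}_n\cdot\vph_n\big)=\iint_Q(\tS_n-K_np_n\tI):(\psi\cR f_n+{\bf z}_n\otimes\nabla\psi).
\]
Likewise, $\overline\vph$ is admissible in the limit of (H3). Since $\nabla\vph_n$ belongs to $\cA$, Lemma \ref{Lalg} gives $D_n\vph_n\rightharpoonup D_\vu\overline\vph$ in $L^2W^{1,s}$. By (\ref{c2}), the first term converges to its counterpart in the limit equation. So do the terms containing ${\bf F}_n$ and $\nabla\psi$, by uniform convergence of ${\bf z}_n$. What remains is (\ref{c6}).
\end{proof}

\subsection{Fundamental lemma}

We would like to test (H3) with $\vu_n-\vu$, but nothing controls the time derivative of this function. We use instead the projection of its gradient onto the closure of $\cA$. The resulting relation resembles a cell problem in homogenization, cf. \cite{Tar}.

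\begin{Lemma}\label{Lfund}
The function $\sigma=(\var p)^{1/2}$ belongs to $L^2(Q)$. For every $q\in\cB$ and $i=1,2$,
\begin{equation}\label{c7}
\av{(p+q)\,d}\ge-C\big(\nu\{\vr_i=0\}\,|\nabla\vu|^2+\var q\big)\quad\mbox{a.e. in }Q_T .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: the projection.} Equip the bounded sequences in $L^2(Q)$ with the product $(f,g)=\lim_n\iint_Qf_ng_n$. Factoring out null sequences and completing, we obtain a Hilbert space $\mathcal H$. Let $\mathcal H_0$ be the closure of $\cA$ in $\mathcal H$, and let $\Pi$ be the orthogonal projection onto $\mathcal H_0$. We use the same symbols for vector and matrix fields. Constant sequences form a copy of $L^2(Q)$ inside $\mathcal H_0$, and the projection onto this copy is $f\mapsto\overline f$.

The operators $\cR$, $K=(K_n)$, $A=(A_n)$, and multiplication by a smooth $\psi$ are bounded and self-adjoint on $\mathcal H$. By Lemma \ref{Lalg} they leave $\mathcal H_0$ invariant, so \emph{they commute with $\Pi$}. Moreover, $K$ commutes with $\psi$, since $\|[K_n,\psi]\|_{L^2\to L^2}\to0$. Put
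\[
G'=\Pi(\nabla\vu_n-\nabla\vu),\qquad G=\nabla\vu+G' .
\]
Then
\[
G'\perp L^2(Q),\qquad \cR G'=G',\qquad \Pi(\tS_n)=AG,\qquad \Pi(d_n)=K\tr G' .
\]
By Lemma \ref{Lalg}, $\Pi(\vu_n-\vu)=0$. Hence $\psi G'=\Pi\nabla(\psi(\vu_n-\vu))$ is also fixed by $\cR$, and (\ref{p2}) gives
\begin{equation}\label{c8}
(A\psi G',\psi G')\ge\mu\|\psi G'\|^2 .
\end{equation}

\emph{Step 2: the pressure fluctuation.} Let $\tilde p_k=(T_k(p_n)-\av{T_k(p)})\in\mathcal H_0$. By (H4),
\[
\|\tilde p_k\|^2=\iint_{Q_T}\var T_k(p).
\]
In case (I), $\sigma\in L^2(Q)$ by (H1). In case (II), take $f_n=T_k(p_n)\tI$ in (\ref{c6}). Then $\tr\cR f_n$ is $T_k(p_n)$ minus its spatial mean, and that mean converges uniformly in time. Since $0\le T_k'\le1$, we find for $0\le\psi\le1$ that
\[
\iint_Q\psi\var T_k(p)\le\iint_Q\psi\big(\av{pT_k(p)}-\av p\av{T_k(p)}\big)=\big(\psi\tS_n,\cR(\tilde p_k\tI)\big)\le C\|\tilde p_k\| .
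\]
Letting $\psi\uparrow1_{Q_T}$ gives $\|\tilde p_k\|\le C$. By Fatou's lemma, $\sigma\in L^2(Q)$.

Now $\var(p-T_k(p))\le\sigma^2$, and this variance tends to zero a.e. Thus $\tilde p_k$ converges in $\mathcal H_0$ to some $\tilde p$. The $L^{1+\vartheta}$ bound makes $p_n-T_k(p_n)$ small in $L^{1+\vartheta/2}(Q)$, uniformly in $n$. Therefore
\[
\lim_n\iint_Qp_ng_n-\iint_Q\av p\,\overline g=(\tilde p,g)\qquad\mbox{for all }g\in\cA .
\]
With $g=K(\psi\tr\cR f)$, identity (\ref{c6}) becomes
\begin{equation}\label{c9}
\big(\psi(AG-\tS),\cR f\big)=(\psi\tilde p,K\tr\cR f).
\end{equation}
Both sides are continuous in $f$, so (\ref{c9}) holds for all $f\in\mathcal H_0$.

\emph{Step 3: testing with $G'$.} Take $f=G'$ and replace $\psi$ by $\psi^2$. This yields
\begin{equation}\label{c10}
(\psi^2AG,G')=(\psi^2\tilde p,d_n)=\lim_{k\to\infty}\iint_Q\psi^2\av{T_k(p)d}=\iint_Q\psi^2\av{p\,d}.
\end{equation}
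Let $\tilde q=(q(\vr_{1,n},\vr_{2,n})-\av q)\in\mathcal H_0$ and $\overline A=\overline\chi\tS_1+(1-\overline\chi)\tS_2$. Since $G'\perp L^2(Q)$,
\[
\iint_Q\psi^2\av{(p+q)d}=(A\psi G',\psi G')+\big((A-\overline A)\psi\nabla\vu,\psi G'\big)+\big(\psi\tilde q,K\tr(\psi G')\big).
\]
By (\ref{c8}) and Young's inequality, the right-hand side is at least
\[
-C\iint_Q\psi^2\big(v|\nabla\vu|^2+\var q\big).
\]
As $\psi$ is arbitrary, (\ref{c7}) follows from (\ref{c5}).
\end{proof}

\subsection{Transport of moments}

We next follow moments of $\nu$ in time, as Serre \cite{Se} did for one fluid. Let $B_1,\dots,B_6$ be the functions
\[
\vr_1,\quad \vr_2,\quad \pi_1,\quad \pi_2,\quad y_\delta(\vr_1),\quad j(\vr_1):=\frac1{1+\vr_1}.
\]
For a function $B$ of the densities define
\begin{equation}\label{c11}
R[B]=-\av{B^*}\Div\vu+\av{(B-B^*)d}-\delta\sum_i\av{B_i^*\pi_i}.
\end{equation}
Put $f=(\av{B_m})_{m\le6}$ and $R=(R[B_m])_{m\le6}$. Let $f_0$ be the vector $(B_m)$ evaluated at the limit initial densities. For $F=\Phi(f)$ we write
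\[
\dot F=\nabla\Phi(f)\cdot R .
\]
This is a pointwise expression, the formal material derivative of $F$.

\begin{Lemma}\label{Lmom}
Let $\Phi\in C^1(\R^6)$ with $\Phi(f_0)=0$. Suppose that $F=\Phi(f)\in L^2(Q)$, $0\le F\le C(1+|f|)$, and $\dot F+F\Div\vu\le g$ a.e., where $g\in L^1(Q)$. Then
\[
\int_\T F(\tau,\cdot)\le\int_0^\tau\!\!\int_\T g\qquad\mbox{for a.a. }\tau .
\]
\end{Lemma}

\begin{proof}
Define $f^k$, $f_0^k$, $R^k$ in the same way from $T_k(B_m)$. By (H2) and Lemma \ref{Lalg}, $D_\vu f^k=R^k$, with initial value $f_0^k$. In case (II) we use here that $\delta_n\pi_i\to0$ in $L^2(Q)$.

For $B=T_k(B_m)$, concavity of $T_k$ and (\ref{c3}) give
\[
|B_i^*|\le CB\le C(1+T_k(|p|)).
\]
Since $T_k(|p|)$ is a $1$-Lipschitz function of $p$,
\[
\av{T_k(|p|)^2}^{1/2}\le\av{T_k(|p|)}+\sigma\le C|f^k|+\sigma .
\]
Consequently,
\begin{equation}\label{c12}
|R^k|\le C(1+|f^k|)(|\Div\vu|+\Theta)+g_0,\qquad g_0=C\big(\sigma\Theta+\delta\av{1+p^2}\big)\in L^1(Q).
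\end{equation}
As $\av{p^2}<\infty$ a.e., we have $f^k\to f$ and $R^k\to R$ a.e., and (\ref{c12}) also holds for $f$ and $R$.

Apply (B) to $\Psi(f^k)$, where $\Psi\in C_c^1(\R^6)$. On the support of $\Psi$, (\ref{c12}) provides an integrable majorant. Letting $k\to\infty$, we obtain
\[
\int_\T\Psi(f)(\tau,\cdot)=\int_\T\Psi(f_0)+\int_0^\tau\!\!\int_\T\big(\nabla\Psi(f)\cdot R+\Psi(f)\Div\vu\big).
\]
Choose $\Psi(f)=\Phi(f)\zeta(|f|/l)$, where $0\le\zeta\le1$ is smooth, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. The term containing $\zeta'$ is bounded by
\[
C\,1_{\{|f|\ge l\}}\big(F(|\Div\vu|+\Theta)+g_0\big).
\]
Since $F\in L^2(Q)$, it tends to zero in $L^1(Q)$ as $l\to\infty$.
\end{proof}

Below, $\beta(z)=z/(z+\xi)$ for $z\ge0$, extended to a $C^1$ function on $\R$. As $\xi\downarrow0$, we have $\beta(z)\uparrow1_{\{z>0\}}$, while $z\beta'(z)\to0$ and $0\le z\beta'(z)\le1$.

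\subsubsection{The first fluid}

Fix $L>2$. In this part the constants may depend on $L$, but not on $\xi$. For $a\in[1/L,L]$ and $z\ge0$ put
\[
N(z,a)=\begin{cases}|z-a|^2,& z\in[1/(2L),2L],\\ 1+\pi_1(z)+y_\delta(z),&\mbox{otherwise}.\end{cases}
\]
Write $\phi(z|a)=\phi(z)-\phi(a)-\phi'(a)(z-a)$. If $\phi$ is $C^2$ on $(0,\infty)$, Taylor's formula shows that
\begin{equation}\label{c13}
\phi\le C(1+\pi_1+y_\delta)\ \mbox{ on }[0,\infty)\quad\Longrightarrow\quad\phi(z|a)\le CN(z,a).
\end{equation}
Set
\[
H=\frac{\pi_1}{\gamma_1-1}+\frac{y_\delta}{1+\alpha}+Mj .
\]
The quantity $j(z|a)=(z-a)^2(1+z)^{-1}(1+a)^{-2}$ is at least $c|z-a|^2$ on $[1/(2L),2L]$ and at least $c(1+z)$ elsewhere. We can therefore fix $M=M(L)$ so large that $H(z|a)\ge cN(z,a)$. Define the defect
\[
e=\av{H(\vr_1)}-H(r_1)+\frac{\av{\pi_2}}{\gamma_2-1}.
\]
On the set $\{1/L\le r_1\le L\}$, which lies in $Q_T$,
\begin{equation}\label{c14}
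e\ge c\av{N(\vr_1,r_1)+\pi_2},\qquad\mbox{in particular}\quad\nu\{\vr_1=0\}\le Ce .
\end{equation}

A direct computation gives $H^*-H+\pi_2=p+q$, where
\[
q=M(j^*-j)+\frac{\delta\,y_\delta(\vr_1)}{\vr_1+\delta}\in\cB,
\]
the last term being absent if $\delta=0$. On the same set, (\ref{c11}) yields
\[
\dot e\le-\Big(\av{H^*}-H^*(r_1)+\frac{\gamma_2\av{\pi_2}}{\gamma_2-1}\Big)\Div\vu-\av{(p+q)d}+\av{\phi(\vr_1)},
\]
where $\phi(z)=\delta\pi_1(z)\big(H'(r_1)z-H^*(z)\big)$.

We estimate the three terms. The coefficient of $\Div\vu$ is bounded in modulus by $Ce$, by (\ref{c13}) applied to $\pm H^*$. For the second term we use Lemma \ref{Lfund}, (\ref{c14}), and $\var q\le\av{|q-q(r_1)|^2}\le Ce$. Finally, $\phi$ is bounded above and $\phi(r_1)=0$, so $\av\phi\le Ce$ by (\ref{c13}). Altogether,
\begin{equation}\label{c15}
\dot e\le C_L\,e\,(1+|\nabla\vu|^2)\quad\mbox{a.e. on }\{1/L\le r_1\le L\}.
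\end{equation}

Take $h\in C_c^1((1/L,L))$ with $0\le h(z)\le z$, $h(z)=z$ on $[2/L,L/2]$, and $|h'|$ bounded independently of $L$. The function $F=h(r_1)\beta(e)$ is bounded. It vanishes initially, because the limit initial densities have zero product. By (\ref{c15}),
\[
\dot F+F\Div\vu\le\Big(\big(h(r_1)-r_1h'(r_1)\big)\Div\vu-\delta h'(r_1)\av{\vr_1\pi_1}\Big)\beta(e)+C_L\,e\beta'(e)(1+|\nabla\vu|^2).
\]
We apply Lemma \ref{Lmom} and let $\xi\to0$. The last term disappears by dominated convergence, and
\[
\int_\T\big(h(r_1)1_{\{e>0\}}\big)(\tau,\cdot)\le C\iint_{\{r_1\notin[2/L,L/2]\}}\big(r_1|\Div\vu|+\delta\av{\vr_1\pi_1}\big),
\]
with $C$ \emph{independent} of $L$. Since $r_1\in L^2(Q)$, the right-hand side tends to zero as $L\to\infty$. By (\ref{c14}), $e>0$ unless $(\vr_1,\vr_2)=(r_1,0)$ $\nu$-almost surely. We conclude that
\begin{equation}\label{c16}
(\vr_1,\vr_2)=(r_1,0)\quad\nu\mbox{-almost surely, a.e. on }\{r_1>0\}.
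\end{equation}
In particular, $r_1r_2=0$.

\subsubsection{The second fluid}

The density $r_2$ need not be square integrable, so we use a scale invariant defect. It is related to the quantity $(\overline{\vr^\gamma}-\vr^\gamma)^{1/\gamma}$ of Bresch and Burtea \cite{BB}. On $\{r_2>0\}$ we have $r_1=0$, so $p=\pi_2$ $\nu$-almost surely. On this set put
\[
Z=\av{\vr_2^\gamma}^{1/\gamma}\ge r_2,\qquad s=1-\frac{r_2}Z .
\]
H\"older's inequality gives $r_2\le\nu\{\vr_2>0\}^{1-1/\gamma}Z$, so $\nu\{\vr_2=0\}\le Cs$. Moreover,
\begin{equation}\label{c17}
Z-r_2\le\av{|Z-\vr_2|^\gamma}^{1/\gamma}\le\av{|Z^\gamma-\vr_2^\gamma|}^{1/\gamma}\le(\sigma/a_2)^{1/\gamma}\in L^2(Q).
\end{equation}
In $\dot s$ the terms with $\Div\vu$ cancel:
\[
\dot s=\delta\,\frac{\av{\vr_2\pi_2}\av{\vr_2^\gamma}-\av{\vr_2}\av{\vr_2^\gamma\pi_2}}{Z^{1+\gamma}}-\frac{\gamma-1}{\gamma a_2}\,\frac{r_2}{Z^{1+\gamma}}\av{p\,d}.
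\]
The first term is non-positive, by Chebyshev's inequality for the increasing functions $\vr_2^{\gamma-1}$, $\pi_2$ and the measure $\vr_2\nu$. Lemma \ref{Lfund} with $q=0$ therefore gives
\[
\dot s\le Cs\,Z^{-\gamma}|\nabla\vu|^2 .
\]

Let $h(z)=(z-\lambda)_+^2/z$, where $\lambda>0$. Then $0\le h\le z$, $h'\ge0$ and $|h-zh'|\le2\lambda$. Put $F=h(r_2)\beta(s)$. Since $Z\ge r_2$, and $h(r_2)=0$ for $r_2\le\lambda$, this is a $C^1$ function of $f$, after a modification away from the range of $f$. It vanishes initially and satisfies $F\le r_2$. Also $F\le(Z-r_2)/\xi$, so $F\in L^2(Q)$ by (\ref{c17}). Finally,
\[
\dot F+F\Div\vu\le2\lambda|\Div\vu|+C\lambda^{1-\gamma}s\beta'(s)|\nabla\vu|^2 .
\]
We apply Lemma \ref{Lmom}, let $\xi\to0$, and then let $\lambda\to0$. It follows that $s=0$ a.e. on $\{r_2>0\}$. By strict convexity, $\vr_2=r_2$ $\nu$-almost surely there.

Where $r_i=0$, we trivially have $\vr_i=0$ $\nu$-almost surely. Together with (\ref{c16}), this shows that $\vr_{i,n}\to r_i$ and $y_n\to y_\delta(r_1)$ in measure. Convergence of $y_n$ and $p_n$ in $L^1(Q)$ follows from (H1).

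\subsection{The limit stress}

We now have $\tilde p=0$, so (\ref{c10}) reads $(\psi^2AG,G')=0$. Hence
\[
\iint_Q\psi^2\tS:\nabla\vu=(\psi^2AG,\nabla\vu)=(\psi^2AG,G)\le\lim_n\iint_Q\psi^2\tS_n:\nabla\vu_n .
\]
The inequality holds because $\psi^2A$ is non-negative and commutes with $\Pi$.

For every matrix $W$,
\[
A_nW:W\ge c_0\Big(|A_nW|^2+\Big|W+W^t-\frac23\tr W\,\tI\Big|^2\Big).
\]
The corresponding inequality in $\mathcal H$ applies to $\psi G$. The projection onto $L^2(Q)$ does not increase norms, and it maps $\psi AG$ to $\psi\tS$ and $\psi G$ to $\psi\nabla\vu$. As $\psi$ is arbitrary, (\ref{m6}) follows. Approximating $\zeta1_{Q_T}$ from below by functions $\psi^2$ gives (\ref{c1}). This proves Proposition \ref{P}.

\section{Singular limits}\label{s}

\subsection{Penalization limit}

Fix a small $\delta$ and let $\ep\to0$ in the solutions of Section \ref{p}. Hypotheses (H1)--(H3) of case (I) follow from (\ref{p4}), (\ref{p6}), (\ref{p8}) and (\ref{p10}). Indeed, $\Lambda_\ep$ is bounded in $L^{6/5}(Q)$ and $\sqrt{\Lambda_\ep}\vu_\ep$ in $L^2(Q)$, so ${\bf F}_\ep=-\Lambda_\ep\vu_\ep$ is equi-integrable. By (\ref{p8}), the limit velocity satisfies $(\vu-\vV)\cdot\vn=0$ on $\Gamma_t$.

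We verify (H4) by the argument of \cite[Lemma 4.1]{FKNNS}. The weak limit $r\in L^2(Q)$ of the total density satisfies $\partial_tr+\Div(r\vu)\le0$ and initially vanishes outside $\Omega_0$. Let $\ell_0$ be smooth on $\T$, negative in $\Omega_0$ and positive outside $\overline\Omega_0$, with $\nabla\ell_0\ne0$ on $\Gamma_0$. Define $\ell$ by $\ell(t,\vX(t,x))=\ell_0(x)$. Testing with $\min\{\ell^+/\xi,1\}$, we obtain
\[
\int_{\{\ell(\tau,\cdot)>\xi\}}r(\tau,\cdot)\le\frac1\xi\iint_{\{0<\ell<\xi\}}r\,|(\vu-\vV)\cdot\nabla\ell|
\le\|r\|_{L^2(\{0<\ell<\xi\})}\Big\|\frac{(\vu-\vV)\cdot\nabla\ell}\ell\Big\|_{L^2(\{\ell>0\})}.
\]
The last norm is finite by Hardy's inequality, since $(\vu-\vV)\cdot\nabla\ell$ has zero trace on $\Gamma_t$. Letting $\xi\to0$ gives (H4).

Proposition \ref{P} now applies. The densities converge a.e. and the coefficient $\chi_\delta$ converges uniformly. Also $\sqrt{\Lambda_\ep}$ converges in $L^2(Q)$, which identifies the limit of $\Lambda_\ep\vu_\ep$. We obtain $(\vr_{1,\delta},\vr_{2,\delta},\vu_\delta)$ such that
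\[
\vr_{1,\delta}\vr_{2,\delta}=0,\qquad \vr_{i,\delta}=0\ \mbox{ outside }Q_T,\qquad(\vu_\delta-\vV)\cdot\vn|_{\Gamma_t}=0 .
\]
Relations (\ref{p4}) and (\ref{p6}--\ref{p9}) remain valid with $K_\ep$ replaced by the identity and the boundary integrals omitted. In (\ref{p4}) we now require $\vph\cdot\vn|_{\Gamma_t}=0$.

By (C), $\int_0^T\|\vu_\delta\|^2_{W^{1,2}(\Omega_t)}\le C$, uniformly in $\delta$. The flow $\vX$ and an extension operator for $\Omega_0$ provide an extension $\tilde\vu_\delta$ of $\vu_\delta|_{Q_T}$ that is bounded in $L^2W^{1,2}$ and supported in the interior of the cube. Since the densities vanish outside $Q_T$, (\ref{p6}) holds on the whole torus with $\vw=\tilde\vu_\delta$.

\subsection{Pressure estimates}

We omit the index $\delta$ on the unknowns and show that, uniformly in $\delta$,
\begin{equation}\label{s1}
\iint_{Q_T}\big(\pi_1+\pi_2+y_\delta(\vr_1)\big)^{1+\vartheta}\le C .
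\end{equation}
Let $g=g_1-g_2$, where
\[
g_1=T_k\big((1+\pi_1+\pi_2)^\vartheta-1\big),\qquad g_2=T_k\big((1+y_\delta)^\vartheta-1\big).
\]
These functions belong to $\cB$, vanish outside $Q_T$, and satisfy $|(g_m)_i^*|\le Cg_m$. They are bounded in $L^\infty L^{1/\vartheta}$, uniformly in $k$ and $\delta$. By (\ref{p6}) and (\ref{p8}),
\[
\partial_tg+\Div(g\vu)=h,\qquad h\ \mbox{ bounded in }L^2L^s,\quad\frac1s=\vartheta+\frac12 .
\]
Put $J=\det\nabla\vX$ and $\hat g=J\,g\circ\vX$. Then
\begin{equation}\label{s2}
\partial_t\hat g+\Div\big(\hat g\,(\nabla\vX)^{-1}(\vu-\vV)\circ\vX\big)=J\,h\circ\vX
\end{equation}
on the whole torus, and $\hat g$ and $h\circ\vX$ vanish outside $\Omega_0$. Let $m(t)$ be the mean of $\hat g$ over $\Omega_0$. Define $\vph$ by the Piola transform
\[
\vph\circ\vX=J^{-1}\nabla\vX\ \mathfrak B[\hat g-m],
\]
and extend it by zero outside $Q_T$. Then $\Div\vph-g$ is uniformly bounded. By (D) and (\ref{s2}),
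\[
\|\vph\|_{L^\infty W^{1,1/\vartheta}}+\|\partial_t\vph\|_{L^2L^q}\le C,\qquad\frac1q=\vartheta+\frac16 .
\]
In particular, $\vph$ is bounded, as $\vartheta\le1/4$.

By density, $\vph$ multiplied by a cut-off in time is admissible in (\ref{p4}). The momentum is bounded in $L^2L^{6\gamma/(\gamma+6)}$, and $\vr|\vu|^2$ in $L^1L^{3\gamma/(\gamma+3)}$. Since $\vartheta+1/\gamma+1/3\le1$, the two inertial terms are bounded. By (\ref{p8}) and (\ref{p9}), so are the viscous term, the term with $\Lambda$, and the term containing the derivative of the cut-off. Hence $\iint p_\delta\,g\le C$.

As $\min\{\pi_1+\pi_2,y_\delta\}\le C$, the products $(\pi_1+\pi_2)g_2$ and $y_\delta g_1$ are bounded by $C(1+P_\delta)$. Therefore
\[
\iint_{Q_T}\big((\pi_1+\pi_2)g_1+y_\delta g_2\big)\le C,
\]
and letting $k\to\infty$ gives (\ref{s1}).

\subsection{Vanishing exterior viscosity and the sharp interface}

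Let $\delta\to0$. By (\ref{p8}), (\ref{p9}) and (\ref{s1}), the sequence $(\vr_{1,\delta},\vr_{2,\delta},\tilde\vu_\delta)$ satisfies the hypotheses of case (II). Denote the limit given by Proposition \ref{P} by $(\vr_1,\vr_2,\vu,\tS)$. It satisfies $\vr_1\vr_2=0$ and (\ref{m1}), and (\ref{p6}) turns into (\ref{m2}).

The exterior stress disappears, because (\ref{p8}) implies
\[
\|\delta A\nabla\vu_\delta\|_{L^2(Q\setminus Q_T)}\le C\sqrt\delta .
\]
Together with (\ref{p9}), this gives (\ref{m3}).

To obtain (\ref{m4}), we integrate (\ref{p7}) against a non-negative function of $\tau$. The initial energies converge by dominated convergence, and the right-hand side converges. On the left we use (\ref{c1}), Fatou's lemma for $P_\delta$, and weak lower semicontinuity of the kinetic energy.

It remains to identify $\tS$. By (\ref{c4}), $\overline\chi=1$ on $\{\vr_1>0\}$ and $\overline\chi=0$ on $\{\vr_2>0\}$. Since $0\le\chi_\delta\le1$, the convergence of $\chi_\delta$ is strong on both sets, and (\ref{i3}) follows. Assertion (ii) is contained in Proposition \ref{P}.

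Finally, let $b>0$. On $\{\vr_1=0\}$ both $\vr_{1,\delta}$ and $y_\delta(\vr_{1,\delta})$ tend to zero in measure, and hence so does
\[
\frac{\vr_{1,\delta}}{\vr_{1,\delta}+\delta}=\frac1b\,y_\delta(\vr_{1,\delta})\,(\vr_{1,\delta}+\delta)^\alpha .
\]
Thus $\overline\chi=1_{\{\vr_1>0\}}$, the coefficient $\chi_\delta$ converges strongly in all of $Q$, and (i) follows. Theorem \ref{T} is proved.

\section{Discussion}\label{d}

The difference between (i) and (ii) concerns only the vacuum. A liquid with $b>0$ cannot be rarefied to zero density on a set of positive measure with finite energy, so any vacuum belongs to the gas. Two gases may both be rarefied, and our argument does not prevent their massless remnants from mixing finely. We do not know whether the stress on the vacuum can then be taken Newtonian. It is Newtonian if the viscosities coincide, and the question does not arise for a solution without vacuum.

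The second inequality in (\ref{m5}) serves only to make $r_1$ square integrable in the proof of (\ref{c16}). It would be interesting to remove it.

The interface is described by a transported characteristic function, and we claim neither its regularity nor uniqueness of solutions. Surface tension is not covered: the capillary stress is only a measure, whereas Lemma \ref{Lflux} uses test functions with unbounded gradients.

\begin{thebibliography}{99}

\bibitem{BB} D. Bresch and C. Burtea. Global existence of weak solutions for the anisotropic compressible Stokes system. \emph{Ann. Inst. H. Poincar\'e C}, 37, 2020.

\bibitem{BBL} D. Bresch, C. Burtea, and F. Lagouti\`ere. Mathematical justification of a compressible bifluid system with different pressure laws: a continuous approach. \emph{Appl. Anal.}, 101, 2022.

\bibitem{BD} D. Bresch and B. Desjardins. On the existence of global weak solutions to the Navier--Stokes equations for viscous compressible and heat conducting fluids. \emph{J. Math. Pures Appl.}, 87, 2007.

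\bibitem{Ca} A. P. Calder\'on. Commutators of singular integral operators. \emph{Proc. Nat. Acad. Sci. USA}, 53, 1965.

\bibitem{CM} R. R. Coifman and Y. Meyer. On commutators of singular integrals and bilinear singular integrals. \emph{Trans. Amer. Math. Soc.}, 212, 1975.

\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98, 1989.

\bibitem{F} E. Feireisl. On the motion of a viscous, compressible, and heat conducting fluid. \emph{Indiana Univ. Math. J.}, 53, 2004.

\bibitem{FKNNS} E. Feireisl, O. Kreml, \v S. Ne\v casov\'a, J. Neustupa, and J. Stebel. Weak solutions to the barotropic Navier--Stokes system with slip boundary conditions in time dependent domains. \emph{J. Differential Equations}, 254, 2013.

\bibitem{FN1} E. Feireisl and A. Novotn\'y. \emph{Singular Limits in Thermodynamics of Viscous Fluids}. Birkh\"auser, 2009.

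\bibitem{FN2} E. Feireisl and A. Novotn\'y. Two phase flows of compressible viscous fluids. arXiv:2107.00433.

\bibitem{FNP} E. Feireisl, A. Novotn\'y, and H. Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.}, 3, 2001.

\bibitem{JTW} J. Jang, I. Tice, and Y. Wang. The compressible viscous surface-internal wave problem: stability and vanishing surface tension limit. \emph{Comm. Math. Phys.}, 343, 2016.

\bibitem{L} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}. Oxford University Press, 1998.

\bibitem{NP} A. Novotn\'y and M. Pokorn\'y. Weak solutions for some compressible multicomponent fluid models. \emph{Arch. Ration. Mech. Anal.}, 235, 2020.

\bibitem{Se} D. Serre. Variations de grande amplitude pour la densit\'e d'un fluide visqueux compressible. \emph{Phys. D}, 48, 1991.

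\bibitem{Si} J. Simon. Compact sets in the space $L^p(0,T;B)$. \emph{Ann. Mat. Pura Appl.}, 146, 1987.

\bibitem{Ta} A. Tani. Two-phase free boundary problem for compressible viscous fluid motion. \emph{J. Math. Kyoto Univ.}, 24, 1984.

\bibitem{Tar} L. Tartar. \emph{The General Theory of Homogenization}. Springer, 2009.

\bibitem{VWY} A. Vasseur, H. Wen, and C. Yu. Global weak solution to the viscous two-fluid model with finite energy. \emph{J. Math. Pures Appl.}, 125, 2019.

\bibitem{W} H. Wen. On global solutions to a viscous compressible two-fluid model with unconstrained transition to single-phase flow in three dimensions. \emph{Calc. Var. Partial Differential Equations}, 60, 2021.

\bibitem{Z1} S. M. Zodji. A well-posedness result for the compressible two-fluid model with density-dependent viscosity. arXiv:2310.12525.

\bibitem{Z2} S. M. Zodji. Global-in-time discontinuous solutions for the two-phase model of compressible fluids with density-dependent viscosity. arXiv:2510.11383.

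\end{thebibliography}

\end{document}
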